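\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\def\zz{\mathbb{Z}}
\def\qq{\mathbb{Q}}
\def\ccc{\mathcal{C}}
\def\www{\mathcal{W}}
\def\ddd{\mathcal{D}}
\def\AA{\mathbf{A}}
\def\del{\partial}
\def\cs{\operatorname{cs}}
\def\ts{\tau^{\sharp}}
\def\eps{\varepsilon}
\def\fin{\hfill$\square$\medskip}

\begin{document}

\title{Iterated Whitehead doubles are linearly independent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Manolescu and Owens used their invariant $\delta$ to find two independent Whitehead doubles in the smooth concordance group. We prove that all the iterated positive doubles of a single knot $K$ are linearly independent, provided that the instanton invariant $\ts(K)$ is positive. This applies, for instance, to the right-handed trefoil. The proof shows that each doubling costs a definite amount of Yang--Mills energy. We also prove that a knot with $\ts\neq 0$ cannot bound a Casson handle of bounded branching in the four-ball.
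\end{abstract}

\maketitle

\section{Introduction}

In \cite{MO}, Manolescu and Owens defined a homomorphism $\delta$ from the smooth concordance group $\ccc$ to $\zz$, using a correction term of the double branched cover. One of their applications was to the untwisted positive Whitehead double $Wh(K)$. This knot is always topologically slice \cite{FQ}, and $\delta$ together with $\tau$ shows that the doubles of $T(2,3)$ and $T(2,5)$ span a $\zz\oplus\zz$ summand of the subgroup of topologically slice knots. Here we ask what happens when one knot is doubled again and again. Let $Wh^k(K)$ be the $k$-th iterate, and let $\ts$ be the instanton analogue of $\tau$ defined by Baldwin and Sivek \cite{BS1}. Our main result is:

\begin{theorem}\label{main}
If $\ts(K)>0$, then the knots $Wh(K), Wh^2(K), Wh^3(K),\dots$ are linearly independent in $\ccc$.
\end{theorem}

The hypothesis holds for all knots with Thurston--Bennequin invariant $TB(K)\geq 0$, for all nontrivial strongly quasipositive knots, and for all alternating knots of negative signature.

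Rudolph \cite{Ru} proved that no iterated double of $K$ is slice when $TB(K)\geq 0$, and Hedden \cite{He} extended this to $\tau(K)>0$. Hedden and Kirk \cite{HK} found the first infinite independent family of doubles. There are now many such families, for doubles and for other satellites; see \cite{HP}, \cite{NST}, \cite{DISST}, \cite{DHMS}. They are obtained by varying the companion. For a fixed companion, the closest result is due to Park \cite{Pa}, who used $\delta$ to show that the first two doubles of $T(2,2m+1)$ are independent for $m\geq2$. To our knowledge, there was no knot whose iterated doubles were known to span a subgroup of infinite rank. The difficulty is that the usual invariants become constant under iteration:

\begin{corollary}\label{trefoil}
Let $T$ be the right-handed trefoil. For distinct $a,b\geq 1$, the knot $Wh^a(T)\#(-Wh^b(T))$ has $\sigma=\tau=s=\delta=0$, but has infinite order in $\ccc$.
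\end{corollary}

We use the Chern--Simons filtration on instanton homology, as developed by Daemi \cite{Da} and by Nozaki, Sato and Taniguchi \cite{NST}. It gives an invariant $r(K)\in(0,\infty]$ of the $+1$ surgery on $K$, which is finite when $\ts(K)>0$. Unlike the invariants above, it keeps track of the depth of a double:

\begin{theorem}\label{growth}
There is a constant $\eps>0$ such that $r(Wh^{k+2}(K))\geq k\eps$ for all knots $K$ and all $k\geq 0$.
\end{theorem}

This does not yet give independence. For that we prove the same estimate for towers of doubles with bounded branching. We then substitute a hypothetical linear relation into itself, which produces such towers of every height. The idea of accumulating energy along infinitely many cobordisms goes back to Taubes \cite{Ta}, and Kato \cite{Ka} developed gauge theory on Casson handles of bounded type. Energy estimates for a single cobordism appear in \cite{Da} and \cite{NST}. What we add is an estimate that is uniform over an infinite family of cobordisms, and the self-substitution argument.

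The proof applies to other patterns. Call a pattern $P$ \emph{admissible} if it has winding number zero and $P(U)$ is the unknot $U$. The relation $\preceq$ below is recalled in Definition~\ref{order}. The condition $U\preceq P^k(K)$ is automatic for $P=Wh$, and it holds for every admissible $P$ if $K$ can be unknotted by changing positive crossings.

\begin{theorem}\label{patterns}
Let $P$ be an admissible pattern. Suppose that $U\preceq P^k(K)$ and $\ts(P^k(K))>0$ for all $k\geq1$. Then the knots $P^k(K)$, $k\geq 1$, are linearly independent in $\ccc$.
\end{theorem}

We can also vary the companion and the depth together. Let $\www_k\subset\ccc$ be the subgroup generated by all $k$-fold doubles. Hedden and Pinz\'on-Caicedo \cite{HP} asked about the graded quotients of filtrations of this kind. Cha and Kim \cite{CK} treated many patterns by topological methods, which cannot see Whitehead doubles. Let $T_m$ be the $(-m)$-twisted positive double of the unknot, so that $T_1=T$.

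\begin{theorem}\label{twist}
The knots $Wh^k(T_m)$, for $k\geq1$ and $m\geq6$, are linearly independent in $\ccc$. For each fixed $k$ they remain independent in $\www_k/\www_{k+2}$, so this group has infinite rank.
\end{theorem}

Finally, every topologically slice knot bounds a Casson handle in $B^4$ (see \cite{Go}). For the knots in Theorem~\ref{main} such a handle has to be complicated. This is an analogue for knots of Kato's result on the $K3$ surface \cite{Ka}.

\begin{corollary}\label{casson}
Suppose that $K$ bounds a Casson handle in $B^4$, and that there is an upper bound on the number of double points in its kinky handles. Then $\ts(K)=0$.
\end{corollary}

We note the limits of these results. The invariant $\ts$ is expected to equal $\tau$, but we do not prove Theorem~\ref{main} under the hypothesis $\tau(K)>0$. We do not decide whether every $\www_k/\www_{k+1}$ has infinite rank, nor whether a nonslice knot can have a slice double \cite[Problem 1.38]{Ki}.

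\section{General facts}

All manifolds are smooth and oriented. We write $E(K)$ for the exterior of $K$, and $S^3_{1/n}(K)$ for its $1/n$ surgery. Framings are measured against the Seifert framing. The satellite of $K$ with pattern $P$ and framing $t$ is denoted by $P_t(K)$, and $P(K)=P_0(K)$.

\subsection{Negative cobordisms}
The following relation is a framed version of the one studied in \cite{CG} and \cite{CHH}.

\begin{definition}\label{order}
A {\bf negative cobordism} from $(K',t')$ to $(K,t)$ consists of a compact, simply connected, negative definite four-manifold $Z$ with $\del Z=S^3\sqcup -S^3$, and a properly embedded framed annulus $F\subset Z$ that joins $(K,t)$ in the first sphere to $(K',t')$ in the second. We allow $b_2(Z)=0$. If one exists, we write $(K,t)\preceq(K',t')$.

The cobordism is {\bf simple} if the fundamental group of the exterior of $F$ is generated by a meridian and the framed longitude is trivial in it. We then write $(K,t)\prec(K',t')$. When $t=t'=0$ we omit the framings.
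\end{definition}

The relation $\preceq$ is transitive, and it holds between concordant knots. If $t=t'=0$, then $F$ has self-intersection zero, so it is null-homologous. Performing $1/n$ surgery along $F$ then gives a negative definite four-manifold $W$ with
\begin{equation}\label{surgery}
H_1(W;\zz)=0,\qquad \del W=S^3_{1/n}(K)\sqcup -S^3_{1/n}(K').
\end{equation}
If the cobordism is simple, then $W$ is simply connected.

\begin{lemma}\label{functor}
(a) If $K_1\preceq K_1'$ and $K_2\preceq K_2'$, then $K_1\#K_2\preceq K_1'\#K_2'$.

(b) If $P$ is admissible and $(K,t)\preceq(K',t')$, then $P_t(K)\preceq P_{t'}(K')$.

Both statements also hold with $\prec$ in place of $\preceq$ throughout.
\end{lemma}

\noindent{\bf Proof.} For (a), form the connected sum of the two cobordisms along spanning arcs of the annuli. The new exterior is the union of the old ones along a neighborhood of a meridian, so simplicity is preserved.

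For (b), the framing identifies a neighborhood of $F$ with $V\times I$, where $V=S^1\times D^2$. Consider the annulus $P\times I$. The knot $P$ bounds a surface in $V$, and this surface gives a framing of the annulus which is the Seifert framing at both ends. Suppose that $F$ is simple. By van Kampen's theorem, the group of the new exterior is a quotient of $\pi_1(V\setminus P)$ in which the longitude of $V$ dies. It is therefore a quotient of $\pi_1(S^3\setminus P(U))=\zz$, and the new cobordism is simple. \fin

The next lemma is the usual blow-up construction; compare \cite{CG}, \cite{OwS}.

\begin{lemma}\label{twisting}
(a) If $K$ is obtained from $K'$ by changing a positive crossing to a negative one, then $K\preceq K'$.

(b) If $K$ has unknotting number at most $v$, and $m>4v$, then $(K,t+m)\prec(U,t)$ for every $t$.
\end{lemma}

\noindent{\bf Proof.} Let $c_1,\dots,c_n$ be an unlink in the complement of a knot $K'$, with linking numbers $d_i=\operatorname{lk}(c_i,K')$. Attaching $(-1)$-framed two-handles to $S^3\times I$ along the $c_i$ gives a negative cobordism, with annulus $K'\times I$. At the top, the knot has acquired a right-handed full twist at each $c_i$, and its framing has increased by $\sum d_i^2$. A twist on two strands with $d_i=0$ changes a positive crossing to a negative one. A twist with $d_i=\pm2$ does the opposite. This proves (a).

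For (b), pass from $U$ to $K$ with at most $v$ such twists. They raise the framing by at most $4v$. Bring the total up to $m$ by twisting along meridians of $U$, which does not change the knot. At least one meridian is used. The exterior of the annulus is obtained from $E(U)\times I$ by attaching the two-handles, so it is simply connected. \fin

Changing a crossing in the clasp shows that, for every knot $X$,
\begin{equation}\label{clasp}
Wh^-(X)\preceq U\preceq Wh(X),
\end{equation}
where $Wh^-$ is the double with a negative clasp.

\subsection{Instanton invariants}
We use two of the invariants $r_s(Y)\in(0,\infty]$ of an integral homology sphere $Y$, namely those with $s=0$ and $s=-\infty$. The second is equivalent to Daemi's invariant $\Gamma_{-Y}(1)$ from \cite{Da}. Let $h$ be the instanton Fr\o yshov invariant \cite{Fr}.

\begin{theorem}[\cite{NST}]\label{nst}
We have $r_0(Y)\leq r_{-\infty}(Y)$ and $r_s(S^3)=\infty$. Furthermore:

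(a) If $W$ is negative definite, $b_1(W)=0$ and $\del W=Y_1\sqcup-Y_2$, then $r_s(Y_1)\geq r_s(Y_2)$. The inequality is strict if $W$ is simply connected and $r_s(Y_1)<\infty$.

(b) $r_0(Y_1\#Y_2)\geq\min\{r_0(Y_1),r_0(Y_2)\}$.

(c) $r_{-\infty}(Y)<\infty$ if and only if $h(Y)<0$.
\end{theorem}

We set $r(K)=r_{-\infty}(S^3_1(K))$. By (\ref{surgery}),
\begin{equation}\label{mono}
K\preceq K'\quad\Longrightarrow\quad r(K)\geq r(K').
\end{equation}

The invariant $\ts$ is a concordance homomorphism, and $2\ts$ is a slice-torus invariant \cite{BS1}. In particular, $\ts$ satisfies the slice-Bennequin inequality, and it equals $-\sigma/2$ for alternating knots. It is insensitive to the orientation of the knot. We need two further facts about it.

\begin{theorem}\label{tau}
Suppose that $\ts(K)>0$. Then:

(a) $h(S^3_1(K))<0$, and hence $r(K)<\infty$.

(b) $\ts(Wh(K))=1$.
\end{theorem}

Part (a) is due to Baldwin and Sivek \cite{BS2}. Part (b) is the computation of Li and Ye \cite{LY} for the invariant $\tau_I$, which equals $\ts$ by \cite{GLW}. When $TB(K)\geq0$, part (b) also follows from the slice-Bennequin inequality and Rudolph's estimate $TB(Wh(K))\geq1$ \cite{Ru}.

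\section{An energy gap}

In this section we make the strict inequality of Theorem~\ref{nst}(a) quantitative, with a constant that depends only on one piece of the cobordism. Fix a simple negative cobordism $K\prec K'$, where $K$ has Alexander polynomial one. Let $C$ be the exterior of the annulus, and let $E=E(K)\subset\del C$. Thus $\pi_1(C)=\zz$.

The group $G=\pi_1(E)$ is generated by a meridian together with finitely many elements $g_1,\dots,g_l$ of its commutator subgroup. For a representation $\rho:G\to SU(2)$ put
$$\nu(\rho)=\max_i|\rho(g_i)-1|,$$
using the operator norm. This depends only on the conjugacy class of $\rho$, and it vanishes exactly when $\rho$ is abelian.

\begin{lemma}\label{isolated}
There is $\nu_0>0$ such that $\nu(\rho)\geq\nu_0$ for every nonabelian $\rho$.
\end{lemma}

\noindent{\bf Proof.} The subgroup $[G,G]$ is normally generated by the $g_i$, and it is perfect because $\Delta_K=1$. So each $g_i$ is a product of commutators of words in conjugates of the $g_j$. In $SU(2)$ we have
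$$|xy-1|\leq|x-1|+|y-1|,\qquad |[x,y]-1|\leq2|x-1|\,|y-1|.$$
It follows that $\nu(\rho)\leq c\,\nu(\rho)^2$, for a constant $c>0$ independent of $\rho$. Take $\nu_0=1/c$. \fin

Let $C^+=C\cup(E\times[0,\infty))$. Choose a metric on $C$ that is a product near $E(K)$ and $E(K')$, and extend it cylindrically to $C^+$. We will measure curvature on the regions
\begin{equation}\label{regions}
C\cup(E\times[0,2])\qquad\text{and}\qquad E\times[s-1,s+1],\quad s\geq1.
\end{equation}
Represent the $g_i$ by based loops in the interior of $E$. For an $SU(2)$ connection $\AA$ on $C^+$, define $\nu_s(\AA)$ by the same formula as $\nu$, using the holonomies around the loops $g_i\times\{s\}$. This is gauge invariant and continuous in $s$.

\begin{lemma}\label{gap}
There is $\eps>0$ with the following property. Suppose that $\sup|F_\AA^+|\leq\eps$, and that $\frac1{8\pi^2}\int|F_\AA|^2\leq\eps$ on each of the regions (\ref{regions}). Then $\nu_s(\AA)<\nu_0/2$ for all $s\geq1$.
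\end{lemma}

\noindent{\bf Proof.} Consider a sequence of connections on a fixed four-manifold, with $\|F\|_{L^2}\to0$ and $\sup|F^+|\to0$. By Uhlenbeck's gauge fixing theorem and elliptic regularity \cite{Uh}, \cite{DK}, a subsequence converges modulo gauge to a flat connection. The convergence is in $L^p_1$ on compact subsets of the interior, for every finite $p$. In particular it is uniform on such subsets, so holonomies converge.

Apply this first to $C\cup(E\times[0,2])$. Every flat connection there is abelian, so $\nu_1(\AA)<\nu_0/2$ once $\eps$ is small enough. Next apply it to the bands $E\times[s-1,s+1]$, which are all isometric. By Lemma~\ref{isolated}, a flat connection on a band has $\nu=0$ or $\nu\geq\nu_0$. So for $\eps$ small enough we have $\nu_s(\AA)\neq\nu_0/2$ for every $s\geq1$. The conclusion follows by continuity in $s$. \fin

We now recall the construction of $r_{-\infty}$ from \cite{NST}; see also \cite{Da} and \cite{Do}. Fix a metric on a homology sphere $Y$ and a small generic holonomy perturbation $\pi$. The Floer complex $C_*(Y,\pi)$ is a $\zz$-graded complex over $\qq$. It is generated by the irreducible critical points of the perturbed Chern--Simons functional $\cs_\pi$, modulo gauge transformations of degree zero. Counting trajectories to the trivial connection gives a linear map $D:C_1(Y,\pi)\to\qq$. For a nonzero chain $x$, let $\ell(x)$ be the largest value of $\cs_\pi$ on a generator occurring in $x$, and put
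$$r(Y,\pi)=\inf\{\ell(x)\mid x\in C_1(Y,\pi),\ \del x=0,\ Dx\neq0\}.$$
The definition of $r_{-\infty}(Y)$ amounts to saying that it is the limit of $r(Y,\pi)$ as $\pi\to0$. It does not depend on the metric.

Suppose that $W$ is negative definite, with $H_1(W;\zz)=0$ and $\del W=Y_1\sqcup-Y_2$. Attach cylindrical ends and choose any metric that is a product on them. For small generic perturbations we obtain a chain map of degree zero
$$f_W:C_*(Y_1,\pi_1)\to C_*(Y_2,\pi_2),$$
with $Df_W(x)=\pm Dx$ for all cycles $x$ of degree one. If $\beta$ occurs in $f_W(\alpha)$, then there is a perturbed instanton $\AA$ with limits $\alpha$ and $\beta$. It satisfies
\begin{equation}\label{energy}
\sup|F_\AA^+|=o(1),\qquad \frac1{8\pi^2}\int_R|F_\AA|^2\leq\cs_{\pi_1}(\alpha)-\cs_{\pi_2}(\beta)+o(1).
\end{equation}
Here $R$ is either $W$ together with collars of length two, or a band of length two in one of the ends. The terms $o(1)$ tend to zero with the perturbations, uniformly in $\AA$ and $R$, when $W$ and its metric are fixed.

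The first estimate in (\ref{energy}) holds because the perturbation term is bounded pointwise. For the second, note that the left side then differs by $o(1)$ from the drop of the functional across $R$. The drop across the complement of $R$ is at least $-o(1)$, since the perturbed functional is monotone along the ends.

\begin{proposition}\label{uniform}
Let $W$ be as above. Suppose that $W$ contains finitely many disjoint copies of $C$, each meeting $Y_1$ in $E$ and $Y_2$ in $E(K')$. Suppose also that every nontrivial representation $\pi_1(Y_1)\to SU(2)$ is nonabelian on at least one of these copies of $E$. Then
$$r_{-\infty}(Y_1)\geq r_{-\infty}(Y_2)+\eps,$$
where $\eps$ is the constant of Lemma~\ref{gap}. In particular, $\eps$ does not depend on $W$.
\end{proposition}

\noindent{\bf Proof.} We may assume that $r_{-\infty}(Y_1)$ is finite, in which case so is $r_{-\infty}(Y_2)$. Suppose that their difference is less than $\eps$. Give $W$ a metric that restricts to the chosen one on each copy of $C$, and take a sequence of generic perturbations tending to zero.

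For the $n$-th perturbation, choose a degree one cycle $x_n$ on $Y_1$ with $Dx_n\neq0$, in such a way that $\ell(x_n)\to r_{-\infty}(Y_1)$. Then $Df_W(x_n)\neq0$. So $f_W(x_n)$ contains a generator $\beta_n$ whose Chern--Simons value is at least $r_{-\infty}(Y_2)-o(1)$. This generator occurs in $f_W(\alpha_n)$ for some generator $\alpha_n$ of $x_n$. Let $\AA_n$ be a perturbed instanton joining them.

By (\ref{energy}), for large $n$ the connection $\AA_n$ satisfies the hypotheses of Lemma~\ref{gap} on every copy of $C^+$. Letting $s\to\infty$ in that lemma, we find that $\nu(\alpha_n)\leq\nu_0/2$ on every copy of $E$.

A subsequence of the $\alpha_n$ converges modulo gauge to a flat connection $\alpha$ on $Y_1$. The trivial connection on a homology sphere is a nondegenerate critical point, and the $\alpha_n$ are irreducible, so $\alpha$ is nontrivial. On the other hand, $\nu(\alpha)\leq\nu_0/2$ on every copy of $E$. By Lemma~\ref{isolated}, $\alpha$ is abelian on all of them. This contradicts the hypothesis. \fin

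\section{Iterated satellites}

This section contains the proof of Theorem~\ref{patterns}. Fix an admissible pattern $P$ and positive integers $e_1,\dots,e_N$, with $N\geq1$. Define an operation on knots by
\begin{equation}\label{phi}
\Phi(X)=P^{e_1}(X)\#\cdots\#P^{e_N}(X).
\end{equation}
By Lemma~\ref{functor}, it preserves $\preceq$. Also, $\Phi(U)=U$. Since $P$ has winding number zero and $P(U)=U$, every knot $\Phi(X)$ has Alexander polynomial one.

The pattern $P$ is null-homotopic in the solid torus. Hence there is $u\geq1$ such that $u$ crossing changes in the solid torus turn it into a trivial knot in a ball. Every satellite $P_t(X)$ then has unknotting number at most $u$. Put $v=Nu$ and $m=4v+1$, and let $A$ be the connected sum of $N$ copies of $P_{-m}(U)$.

\begin{lemma}\label{bound}
If $X$ has unknotting number at most $v$, then $\Phi(X)\prec A$. In particular $\Phi(A)\prec A$, and $\Phi^2(X)\preceq A$ for every knot $X$.
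\end{lemma}

\noindent{\bf Proof.} Each knot $P^{e_i-1}(X)$ has unknotting number at most $v$. By Lemma~\ref{twisting}(b), we have $(P^{e_i-1}(X),0)\prec(U,-m)$. Lemma~\ref{functor} gives $P^{e_i}(X)\prec P_{-m}(U)$, and then $\Phi(X)\prec A$. For the last two statements, observe that $A$ and all the knots $\Phi(X)$ have unknotting number at most $Nu=v$. \fin

\begin{proposition}\label{tower}
There is $\eps>0$, depending only on $\Phi$, such that
$$r(\Phi^{j+2}(X))\geq r(\Phi^j(A))\geq j\eps$$
for all knots $X$ and all $j\geq0$.
\end{proposition}

\noindent{\bf Proof.} Lemma~\ref{bound} gives $\Phi^{j+2}(X)\preceq\Phi^j(A)$, so the first inequality follows from (\ref{mono}).

For the second, fix a simple cobordism $\Phi(A)\prec A$. Let $C$ be its exterior, and let $\eps$ be given by Lemma~\ref{gap}. That lemma applies because $\Phi(A)$ has Alexander polynomial one. Put $Y_j=S^3_1(\Phi^j(A))$.

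For any knot $X$, the manifold $S^3_1(\Phi^j(X))$ is the union of $N^j$ copies of $E(X)$ and a three-manifold $M_j$. Neither $M_j$ nor the gluing maps, written in meridians and longitudes, depend on $X$. Taking $X=A$ gives $Y_j$, and taking $X=\Phi(A)$ gives $Y_{j+1}$.

Apply the constructions of Lemma~\ref{functor} to our fixed cobordism, to get a negative cobordism $\Phi^{j+1}(A)\preceq\Phi^j(A)$. Then do $+1$ surgery as in (\ref{surgery}). The result is a negative definite manifold
$$W_j=(M_j\times I)\cup(N^j\text{ copies of }C),$$
with $H_1(W_j;\zz)=0$ and $\del W_j=Y_{j+1}\sqcup-Y_j$.

Let $\rho$ be a representation of $\pi_1(Y_{j+1})$ that is abelian on every copy of $E(\Phi(A))$. Then $\rho$ kills the longitudes of these copies. So its restriction to $M_j$ extends over the manifold obtained by gluing in copies of $E(U)$ instead. That manifold is $S^3_1(\Phi^j(U))=S^3$. Thus $\rho$ is trivial on $M_j$. In particular it kills the meridians of the copies of $E(\Phi(A))$, and so it is trivial.

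Proposition~\ref{uniform} now shows that $r_{-\infty}(Y_{j+1})\geq r_{-\infty}(Y_j)+\eps$ for every $j$. The claim follows by induction. \fin

\begin{corollary}\label{self}
If $L\preceq\Phi(L)$, then $r(L)=\infty$.
\end{corollary}

\noindent{\bf Proof.} Applying $\Phi$ repeatedly gives $L\preceq\Phi(L)\preceq\Phi^2(L)\preceq\cdots$. By (\ref{mono}) and Proposition~\ref{tower}, we have $r(L)\geq r(\Phi^{j+2}(L))\geq j\eps$ for all $j$. \fin

\noindent{\bf Proof of Theorem~\ref{patterns}.} Suppose that $\sum_k a_kP^k(K)=0$ is a nontrivial relation in $\ccc$. Let $k_0$ be the smallest index with $a_{k_0}\neq0$. We may assume that $a_{k_0}>0$. Put $L=P^{k_0}(K)$.

Move the terms with negative coefficients to the right-hand side, and add $P(L)$ to both sides so that the right side is not empty. Every summand on the right has the form $P^e(L)$ with $e\geq1$. The right side is therefore $\Phi(L)$, for an operation $\Phi$ of the form (\ref{phi}).

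The left side is the connected sum of $L$ with knots $P^k(K)$, each of which satisfies $U\preceq P^k(K)$. By Lemma~\ref{functor}(a), we conclude that $L\preceq\Phi(L)$. Corollary~\ref{self} gives $r(L)=\infty$. Since $\ts(L)>0$, this contradicts Theorem~\ref{tau}(a). \fin

\section{Whitehead doubles}

The Whitehead pattern is admissible, and we can take $u=1$ for it.

\medskip
\noindent{\bf Proof of Theorem~\ref{main}.} By Theorem~\ref{tau}(b) and induction, $\ts(Wh^k(K))=1$ for all $k\geq1$. By (\ref{clasp}), we have $U\preceq Wh^k(K)$. Now apply Theorem~\ref{patterns}. \fin

\noindent{\bf Proof of Theorem~\ref{growth}.} This is Proposition~\ref{tower} for $\Phi=Wh$. \fin

\noindent{\bf Proof of Corollary~\ref{trefoil}.} The knot has infinite order by Theorem~\ref{main}. It remains to see that the four invariants of $Wh^k(T)$ do not depend on $k\geq1$.

The signature of an untwisted double is zero. Each knot $J=Wh^{k-1}(T)$ has genus one and $TB(J)\geq1$ \cite{Ru}. Hence $\tau(J)=1$, and the values of $\tau$ and $s$ on $Wh(J)$ are those of the trefoil \cite{LN}.

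By \cite[Section 6]{MO}, we have $\delta(Wh(J))=-4h_0(-(J\#J^r))$, where $J^r$ is the reverse of $J$ and $h_0$ is Rasmussen's invariant. This value of $h_0$ is positive because $\tau(J)>0$. It is at most one because $J\#J^r$ has genus two \cite{Ra}. So $\delta(Wh^k(T))=-4$ for all $k\geq1$. \fin

For Theorem~\ref{twist} we pass to double branched covers, which turn connected sums of knots into connected sums of three-manifolds. By \cite[Proposition 6.1]{MO},
$$\Sigma(Wh(J))=S^3_{1/2}(J\#J^r).$$
Put $R(J)=r_0(\Sigma(Wh(J)))$.

\begin{lemma}\label{cover}
(a) $r_0(-\Sigma(Wh(J)))=\infty$ for every $J$.

(b) If $\ts(J)>0$, then $R(J)<\infty$.

(c) If $J\preceq J'$, then $R(J)\geq R(J')$. If $J\prec J'$ and $R(J)<\infty$, then $R(J)>R(J')$.
\end{lemma}

\noindent{\bf Proof.} Write $X=J\#J^r$. Attach $(+1)$-framed two-handles to $B^4$ along two parallel copies of $X$ with linking number zero. The result is a positive definite manifold bounded by $S^3_{1/2}(X)$. Reversing its orientation and applying Theorem~\ref{nst}(a) gives (a).

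The second handle, with its orientation reversed, is a negative definite cobordism with boundary $S^3_1(X)\sqcup-S^3_{1/2}(X)$. Hence $R(J)\leq r_0(S^3_1(X))\leq r(X)$. Since $\ts(X)=2\ts(J)$, part (b) follows from Theorem~\ref{tau}(a).

Part (c) follows from Lemma~\ref{functor}(a), the cobordism (\ref{surgery}) with $n=2$, and Theorem~\ref{nst}(a). \fin

\noindent{\bf Proof of Theorem~\ref{twist}.} Fix $k\geq1$, and put $R_m=R(Wh^{k-1}(T_m))$. The twist knot $T_m$ is alternating with signature $-2$, so $\ts(T_m)=1$. By Theorem~\ref{tau}(b) and Lemma~\ref{cover}(b), each $R_m$ is finite.

Lemma~\ref{twisting}(b) gives $(U,-m)\prec(U,-m-1)$, and hence $T_m\prec T_{m+1}$. Similarly, if $X$ has unknotting number at most one, then $(X,0)\prec(U,-5)$, and hence $Wh(X)\prec T_5$. Doubling $k-1$ more times and using Lemma~\ref{cover}(c), we get
\begin{equation}\label{chain}
R(Wh^k(X))\geq R_5>R_6>R_7>\cdots
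\end{equation}
for every such $X$.

Let $\mathcal V_k\subset\ccc$ be generated by the knots $Wh^{k+1}(X)$ with $X$ of unknotting number at most one. We claim that the knots $Wh^k(T_m)$, $m\geq6$, are independent modulo $\mathcal V_k$. Otherwise, take a nontrivial relation, and let $n$ be the largest index occurring in it. We may assume that its coefficient is positive.

The double branched cover of a concordance is a rational homology cobordism. So $Y=\Sigma(Wh^k(T_n))$ is rational homology cobordant to a connected sum of copies of
$$-Y,\qquad \pm\Sigma(Wh^k(T_m))\ \text{ with }6\leq m<n,\qquad \pm\Sigma(Wh^{k+1}(X)),$$
for various $X$ of unknotting number at most one. By Lemma~\ref{cover}(a) and (\ref{chain}), each of these has $r_0>R_n$. Parts (a) and (b) of Theorem~\ref{nst} then give $r_0(Y)>R_n$. This is absurd, since $r_0(Y)=R_n$, and the claim follows.

Twist knots and Whitehead doubles have unknotting number at most one. So $\mathcal V_k$ contains $\www_{k+2}$, which proves the second assertion of the theorem. It also contains $Wh^{k'}(T_m)$ for all $k'>k$ and all $m$. Applying the claim to the smallest depth $k$ in a relation proves the first assertion. \fin

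\section{Casson handles}

Recall that a Casson handle is an infinite union of kinky handles, that is, of thickened immersed disks, arranged in stages. For each double point in one stage, a kinky handle of the next stage is attached along a double point loop, with the standard framing \cite{Ca}, \cite{GS}. We say that $K$ bounds a Casson handle if one is smoothly embedded in $B^4$, meeting $S^3$ in its attaching region, and this region is a zero-framed neighborhood of $K$.

Fix $N\geq1$. Let $\ddd_1$ be the set of connected sums of at most $N$ twisted doubles of the unknot, with clasps of either sign. Inductively, let $\ddd_{j+1}$ be the set of connected sums of at most $N$ untwisted doubles of knots in $\ddd_j$, again with clasps of either sign.

Let $\Phi(X)$ be the connected sum of $N$ copies of $Wh(X)$. The corresponding knot $A$ of Lemma~\ref{bound} is the connected sum of $N$ copies of $T_{4N+1}$.

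\begin{lemma}\label{ramified}
If $J\in\ddd_{j+2}$, then $J\preceq\Phi^j(A)$.
\end{lemma}

\noindent{\bf Proof.} A knot $X\in\ddd_1$ has unknotting number at most $N$, so $Wh(X)\preceq T_{4N+1}$ by Lemmas~\ref{twisting} and~\ref{functor}. We also have $Wh^-(X)\preceq U\preceq T_{4N+1}$. Taking connected sums gives the case $j=0$.

If $X\preceq\Phi^j(A)$, then each of $Wh(X)$, $Wh^-(X)$ and $U$ is $\preceq Wh(\Phi^j(A))$, by Lemma~\ref{functor} and (\ref{clasp}). Taking connected sums gives the inductive step. \fin

\noindent{\bf Proof of Corollary~\ref{casson}.} Suppose that every kinky handle has at most $N$ double points, and fix $j\geq0$. Blow up $B^4$ at the double points of the disks in stage $j+3$. These disks become disjoint and embedded in a connected sum $Z_0$ of $B^4$ with copies of $\overline{\mathbb{CP}}{}^2$. Their neighborhoods are two-handles, attached to the first $j+2$ stages along the double point loops of stage $j+2$, with some framings.

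We use the standard Kirby diagram of a kinky handle \cite{GS}. It has one dotted circle for each double point, the double point loops are meridians of these circles, and the attaching circle forms a Whitehead link with each of them. The two-handles cancel the one-handles of stage $j+2$. Each kinky handle of that stage becomes a four-ball, with attaching circle in $\ddd_1$. Repeating this down the stages, we see that the first $j+2$ stages together with the two-handles form a four-ball $B$. The attaching circle is a knot $J\subset\del B$ that belongs to $\ddd_{j+2}$.

Push $B$ slightly into the interior of $Z_0$ and remove its interior. What is left is a negative cobordism from $J$ to $K$. Thus $K\preceq J\preceq\Phi^j(A)$, by Lemma~\ref{ramified}. Proposition~\ref{tower} gives $r(K)\geq j\eps$.

Since $j$ was arbitrary, $r(K)=\infty$, and Theorem~\ref{tau}(a) shows that $\ts(K)\leq0$. The same argument applies to the mirror image of $K$, so $\ts(K)=0$. \fin

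\end{document}
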